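# On the Lusternik–Schnirelmann Category of Closed Manifolds and the Minimal Number of Critical Points

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In [LS] Lusternik and Schnirelmann showed that a smooth function on a closed manifold $M$ has at least $\operatorname{cat}M+1$ critical points. The distance between this estimate and the true minimum, $\operatorname{Crit}M$, has been studied since the work of Takens [T], but the general upper bounds known to us either grow with the dimension or apply only after $M$ is multiplied by a disc. Rudyak and Oprea [RO] closed the gap for symplectically aspherical manifolds by comparing category weight with dimension: there the weights add up to $\dim M$, and no room is left between the lower and upper bounds. In this paper we assign weights to the simplices of a triangulation, and show that the part of the dimension which the weight does not account for costs at most two critical points. It follows that
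$$\operatorname{cat}M+1\le \operatorname{Crit}M\le \operatorname{cat}M+3$$
for every closed connected manifold, with the possible exception of exotic $4$-spheres.

## 2. The Critical Point Problem

Let $M$ be a closed connected smooth manifold of dimension $n\ge2$, with the PL structure given by a smooth triangulation. We use [RS] and [Z] for regular neighborhoods, collapsing and general position.

**Definition 2.1.**

(a) $\operatorname{Crit}M$ is the least number of critical points of a smooth function on $M$.

(b) $\operatorname{cat}M$ is the least $k$ such that $M$ is a union of $k+1$ open sets, each contractible in $M$.

(c) A *filling* of $M$ is a finite family of compact PL $n$-submanifolds, called *pieces*, which cover $M$ and have disjoint interiors. Its *wall* is the union of the boundaries of the pieces.

**Problem 2.2.** Is $\operatorname{Crit}M-\operatorname{cat}M$ bounded by a constant independent of $M$ and of its dimension?

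Takens [T] proved that $\operatorname{Crit}M\le n+1$. Singhof [Si] showed that $M$ is covered by $\operatorname{cat}M+1$ balls when the category is large compared with the dimension, for instance when $n\ge4$ and $\operatorname{cat}M\ge n/2+1$. For $2$-connected $M$ and large $r$, Cornea [C] constructed functions with at most $\operatorname{cat}M+2$ critical points on $M\times D^r$, regular, constant and maximal on the boundary. In the other direction, examples from [I1] and [LSV] have $\operatorname{Crit}M\ge\operatorname{cat}M+2$ (see Remark 4.4). Further accounts are in [CLOT], [I2], [KR] and [ST].

We shall obtain functions from fillings, a method due to Takens (see also [Si], [ST]). The next lemma allows us to move material from one piece to another.

**Lemma 2.3.**

(a) *Let $Q$ be a compact PL manifold, and let $N$ be a second derived neighborhood in $Q$ of a compact polyhedron $A\subset\partial Q$. Then $\overline{Q\setminus N}$ is PL homeomorphic to $Q$.*

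(b) *Let $Q_0,\dots,Q_s$ be a filling, and let $\Gamma_0,\dots,\Gamma_s$ be disjoint compact polyhedra, possibly empty, in its wall. Then there is a filling $B_0,\dots,B_s$ such that $B_i$ is PL homeomorphic to a submanifold of $M$ which collapses to $Q_i\cup\Gamma_i$.*

*Proof.* (a) By uniqueness of regular neighborhoods, we may take $N=N_0\times[0,1]$ in a collar $\partial Q\times[0,2]$, where $N_0$ is a regular neighborhood of $A$ in $\partial Q$. Removing this set from the collar leaves a collar.

(b) Triangulate $M$ so that all $Q_i$ and $\Gamma_i$ are subcomplexes. The second derived neighborhoods $N_i$ of the $\Gamma_i$ are disjoint. Put $W_i=\overline{M\setminus Q_i}$, so that $\Gamma_i\subset W_i$. Then $N_i\cap W_i$ is a regular neighborhood of $\Gamma_i$ in $W_i$ which meets $\partial W_i=\partial Q_i$ in a regular neighborhood of $\Gamma_i\cap Q_i$. Hence $Q_i\cup N_i$ is a manifold which collapses to $Q_i\cup\Gamma_i$.

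Let $B_i$ be the closure of $(Q_i\cup N_i)\setminus\bigcup_{j\ne i}N_j$. We have removed a derived neighborhood of $Q_i\cap\bigcup_{j\neq i}\Gamma_j$, a polyhedron in the boundary of $Q_i\cup N_i$. So $B_i\cong Q_i\cup N_i$ by (a). Each $n$-simplex of the second derived subdivision lies in exactly one $B_i$. ∎

The following is a PL form of Takens's theorem. We include a proof because our pieces need not have smooth corners.

**Theorem 2.4** (cf. [T]). *If $M$ has a filling $Q_0,\dots,Q_s$ in which every piece is a disjoint union of PL balls, then $\operatorname{Crit}M\le s+1$.*

*Proof.* First we make the pieces connected. The wall is connected, since $M$ and the boundary of each ball are. If $Q_i$ is disconnected, there is therefore a PL arc in the wall which joins two components of $Q_i$ and meets $Q_i$ only in its endpoints. Applying Lemma 2.3(b) to this arc reduces the number of balls by one. After discarding empty pieces, we may thus assume that each $Q_i$ is a ball.

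Take a triangulation $K$ in which the $Q_i$ are subcomplexes, and label each simplex by the least $i$ for which it lies in $Q_i$. Let $Z_i$ be the full subcomplex of the barycentric subdivision $K'$ spanned by the barycenters with label $i$. Removing from $Q_i$ the second derived neighborhood of
$$Q_i\cap(Q_0\cup\dots\cup Q_{i-1})\subset\partial Q_i$$
leaves a derived neighborhood of $Z_i$ in $Q_i$. By Lemma 2.3(a) this is a ball. It collapses to $Z_i$, so the regular neighborhoods of $Z_i$ in $M$ are PL balls.

A smooth manifold PL homeomorphic to $\mathbb R^n$ is diffeomorphic to $\mathbb R^n$ [M]. Hence $Z_i$ is the intersection of a sequence of smooth balls, each in the interior of the one before. By the disc theorem [P], the region between two consecutive balls is a smooth product. Writing $Z=\bigcup Z_i$, we obtain a diffeomorphism
$$M\setminus Z\cong M\setminus\{p_0,\dots,p_s\}\tag{1}$$
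under which deleted neighborhoods of $Z_i$ correspond to deleted neighborhoods of $p_i$.

Extend the labels linearly over $K'$ to a Lipschitz function $f_0$. If $x\notin Z$, then $f_0$ is nonconstant on the open simplex containing $x$, so it has positive derivative along some vector at $x$ tangent to this simplex. Extend the vector to a local smooth field. Since $f_0$ is smooth on every closed simplex, its derivative along this field has a positive lower bound almost everywhere near $x$. A partition of unity now gives a smooth field $\xi$ on $M\setminus Z$ with $\xi f_0\ge1$ almost everywhere.

Mollify $f_0$ in a locally finite family of flow boxes of $\xi$ to get smooth functions $f_a$ with $\xi f_a\ge1$. Put $f=\sum\psi_af_a$, where $\{\psi_a\}$ is a subordinate partition of unity with compact supports. Then
$$\xi f=\sum\psi_a\,\xi f_a+\sum(\xi\psi_a)(f_a-f_0).$$
For sufficiently close approximations, $\xi f>0$ on $M\setminus Z$ and $f$ tends to $i$ at $Z_i$. Rescale $\xi$ so that $\xi f=1$.

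It remains to obtain smoothness at the points $p_i$. Given $x\notin Z$, choose a flow box $D^{n-1}\times[-\varepsilon,\varepsilon]$ centered at $x$, with coordinates $(y,t)$ such that $\xi=\partial_t$ and $f=f(x)+t$. Take $\varepsilon$ so small that $(f(x),f(x)+\varepsilon]$ contains no integer. Choose a smooth nondecreasing $\chi\colon\mathbb R\to[0,1]$ which is locally constant outside $[-\varepsilon/4,\varepsilon/4]$ and has $\chi'(0)>0$. Choose also a smooth $a\colon D^{n-1}\to[0,\varepsilon/2]$ with $a(0)=0$ and $a=\varepsilon/2$ near the boundary. Define
$$\varphi_x=\begin{cases}\chi(t-a(y))&\text{in the box},\\ \chi(f-f(x)-\varepsilon/2)&\text{elsewhere}.\end{cases}$$
This function is smooth and is constant near each $Z_i$. Moreover $\xi\varphi_x\ge0$, with strict inequality at $x$.

Through (1), each $\varphi_x$ becomes a smooth function on all of $M$. Countably many of the sets $\{\xi\varphi_x>0\}$ cover $M\setminus Z$. The sum of the corresponding functions, with sufficiently small positive coefficients, converges in $C^\infty(M)$ and has no critical points outside $\{p_0,\dots,p_s\}$. ∎

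Grouping the handles of a triangulation by index recovers the bound $\operatorname{Crit}M\le n+1$. To do better, we group simplices by weight.

## 3. Weights

A cohomology class has *category weight* at least $j$ if it vanishes on every subset covered by $j$ open sets contractible in $M$ (see [FH], [RO]). The weight of a nonzero class is at most its degree and at most $\operatorname{cat}M$, and the weight of a nonzero product is at least the sum of the weights of its factors. The following notion for simplices has some similar properties.

**Definition 3.1.** Let $K$ be a triangulation of $M$.

(a) A *coloring* is any function on the set of simplices of $K$, that is, on the vertices of $K'$. For a set $J$ of colors, $K_J$ denotes the full subcomplex of $K'$ spanned by the vertices with color in $J$. We abbreviate $K_{\{i\}}$ and $K_{\{i,j\}}$ to $K_i$ and $K_{ij}$. The coloring is *categorical* if every $K_i$ is contractible in $M$.

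(b) A *weight of height $k$* is a categorical coloring $w$ with values in $\{0,\dots,k\}$ such that $w(\sigma)\le w(\tau)$ whenever $\sigma$ is a face of $\tau$, and such that the *defect*
$$\delta(\sigma)=\dim\sigma-w(\sigma)$$
always lies in $\{0,\dots,n-k\}$.

The simplices with $w<j$ form a subcomplex covered by the open stars of $K_0,\dots,K_{j-1}$. Thus a class of category weight at least $j$ is represented by a cocycle supported on simplices of weight at least $j$, which explains the name. When $k=n$, as in [RO], all defects are zero.

**Properties of Weights 3.2.**

1. *If $\operatorname{cat}M=k$, every sufficiently fine triangulation has a weight of height $k$.*
2. *Let $w$ be a weight of height $k$. Divide $\{0,\dots,n-k\}$ into consecutive nonempty intervals $I_0,\dots,I_{r-1}$, and put $\beta(t)=a$ for $t\in I_a$. Then*
$$\lambda=w+\beta\circ\delta$$
*is a categorical coloring with at most $k+r$ colors. If $\sigma$ is a face of $\tau$ and $\lambda(\sigma)=\lambda(\tau)$, then $w(\sigma)=w(\tau)$ and the two defects lie in the same interval.*

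*Proof.* (1) Let $U_0,\dots,U_k$ be an open cover by sets contractible in $M$. In a fine triangulation, each vertex can be labeled by an index $i$ such that its closed star lies in $U_i$. Let $w_0(\sigma)$ be the largest label of a vertex of $\sigma$, so that $\sigma\subset U_{w_0(\sigma)}$. Put
$$w(\sigma)=\max\{\dim\sigma-n+k,\ \min\{w_0(\sigma),\dim\sigma\}\}.$$
This function is monotone, and its values and defects lie in the required ranges.

Suppose that $\sigma$ is a proper face of $\tau$ and $w(\sigma)=w(\tau)=i$. Then $\delta(\sigma)<\delta(\tau)$. From $\delta(\sigma)<n-k$ we get $w(\sigma)\le w_0(\sigma)$, and from $\delta(\tau)>0$ we get $w_0(\tau)\le w(\tau)$. So
$$i\le w_0(\sigma)\le w_0(\tau)\le i.$$
Consequently, every component of $K_i$ is a point or lies in $U_i$. As $M$ is connected, $w$ is categorical.

(2) Let $\sigma$ be a proper face of $\tau$, and suppose that $w(\tau)=w(\sigma)+a$ with $a\ge1$. Then $\delta(\tau)\ge\delta(\sigma)-(a-1)$. The function $\beta$ is nondecreasing and increases by at most one at each step, so
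$$\beta(\delta(\tau))\ge\beta(\delta(\sigma))-(a-1).$$
Hence $\lambda(\tau)>\lambda(\sigma)$, and the last assertion follows. In particular, $w$ is constant on each component of a monochromatic subcomplex for $\lambda$. So $\lambda$ is categorical. ∎

The addition in (2) is the device behind the product inequality for category [F], and is related to the use of Ostrand covers in [D]. Singhof's method also proceeds by lowering the dimension of categorical sets. The point of (2) is that two extra colors divide their dimension by three, however large $k$ and $n$ may be.

## 4. The Main Result

**Theorem 4.1.** *Let $n\ge6$. Suppose that a triangulation $K$ of $M$ has a categorical coloring with $s+1$ colors such that $\dim K_i\le d$ and $\dim K_{ij}\le e$ for all $i,j$, where*
$$d+e\le n-2,\qquad 2d+4\le n.$$
*Then $M$ has a filling by at most $s+1$ PL balls, and $\operatorname{Crit}M\le s+1$.*

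*Proof.* We may assume that every color occurs. We shall fill $M$ with regular neighborhoods of the $K_i$, and then make each piece contractible by adding a cone which lies in the wall.

**The filling.** For $x\in M$, let $x_v$ be its barycentric coordinates in $K'$, and let $m_i(x)$ be the largest $x_v$ over the vertices $v$ of color $i$. Put
$$Q_i=\{x: m_i(x)\ge m_l(x)\text{ for all }l\}.$$
This is the derived neighborhood of the full subcomplex $K_i$. So $Q_i$ is a manifold collapsing to $K_i$, and the $Q_i$ form a filling. For $j\ne i$, set
$$W_i=\bigcup_{l\ne i}Q_l,\qquad V_{ij}=Q_j\cap\bigcup_{l\ne i,j}Q_l,\qquad Y_i=\bigcup_l K_{il}.$$
Then $K_i\subset Y_i$ and $\dim Y_i\le e$. The set $V_{ij}$ lies in the wall. It misses $Y_i$, because at each of its points two colors other than $i$ have positive coordinates.

We claim that $V_{ij}$ is a PL $(n-1)$-manifold with boundary $V_{ij}\cap Q_i$. Merge all colors other than $i,j$ into a single color $*$, so that
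$$V_{ij}=\{m_j=m_*\ge m_i\}.$$
Let $x\in V_{ij}$ lie in the open simplex $\tau$ of $K'$. PL coordinates near $x$ are given by the differences of the $x_v$ with $v\in\tau$, together with coordinates in the cone on the link of $\tau$. We may replace the former by the differences within each color and the differences of the maxima over the colors present in $\tau$. Thus $m_j-m_*$ is a local PL coordinate. If color $i$ occurs in $\tau$, then $m_i-m_*$ is another one, and otherwise $m_i<m_*$ near $x$. This proves the claim.

**Retractions.** For $t>0$, let $x^t$ be the point with coordinates proportional to $\min\{x_v,t\}$. It lies in the same open simplex of $K'$ as $x$, and in every $Q_l$ that contains $x$. For a proper subset $J$ of the colors, define
$$\rho_J\colon M\setminus K_J\longrightarrow\bigcup_{l\notin J}Q_l,\qquad \rho_J(x)=x^{\mu(x)},\qquad \mu(x)=\max_{l\notin J}m_l(x).$$
Lowering $t$ from $1$ to $\mu(x)$ shows that $\rho_J$ is a strong deformation retraction. The deformation carries each $Q_l$ and each open simplex into itself.

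**General position.** We use general position in the following form ([RS, Chapter 5], [Z, Chapter 6]). Let $V$ be a PL manifold with $\dim V\ge2d+3$, and let $Y\subset V$ be a closed polyhedron with $\dim Y\le d+1$. Let $P$ be a compact polyhedron with $\dim P\le d+1$, and let $P_0,P_1$ be subpolyhedra with $\dim P_1\le d$. Call a map $g\colon(P,P_1)\to(V,\partial V)$ *clean* on a subpolyhedron $R$ if $g|_R$ is a PL embedding which misses $Y$ and $R\cap g^{-1}(\partial V)=R\cap P_1$.

> (G) A map which is clean on $P_0$ is homotopic, as a map of pairs and rel $P_0$, to a map which is clean on $P$.

Indeed, one first treats $P_1$ inside $\partial V$, using $2d+1<\dim\partial V$. One then pushes the rest of $P$ into the interior of $V$ and uses $2d+2<\dim V$.

**The cones.** Let $C_i$ be the abstract cone with base $K_i$. We construct PL embeddings $g_i\colon C_i\to M$ such that

(i) the images are pairwise disjoint;

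(ii) $g_i(C_i)\subset W_i\setminus Y_i$ and $g_i^{-1}(Q_i)=K_i$;

(iii) $g_i|_{K_i}\colon K_i\to Q_i$ is homotopic in $Q_i$ to the inclusion.

Since $d+e<n$, the inclusion of $K_i$ can be moved off $Y_i$ inside $Q_i$. The resulting map is null-homotopic in $M$, because the coloring is categorical. Since $d+1+e<n$, it extends to a map $C_i\to M\setminus Y_i$. Composing with $\rho_{\{i\}}$ gives a map
$$(C_i,K_i)\longrightarrow(W_i\setminus Y_i,\ \partial Q_i\setminus Y_i)$$
satisfying (iii). Apply (G) to these maps one after another, with $V=W_i\setminus Y_i$, with $P_0$ empty, and with $Y$ the part of the previously embedded cones that lies in $V$. This gives (i)–(iii).

**Moving the cones into the wall.** Fix $i\ne j$ and put
$$P=g_i^{-1}(Q_j),\qquad P_0=g_i^{-1}(V_{ij}),\qquad P_1=P\cap K_i.$$
Because $g_i(C_i)\subset W_i$, the frontier of $P$ in $C_i$ lies in $P_0$. Because $g_i(C_i)$ misses $K_{ij}$, the composite $\rho_{\{i,j\}}\circ g_i$ is defined. The retraction preserves $Q_i$ and $Q_j$, so this composite restricts to a map
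$$(P,P_1)\longrightarrow(V_{ij},\partial V_{ij})$$
which equals $g_i$ on $P_0$.

Now $\dim V_{ij}=n-1\ge2d+3$. Apply (G) to this map, taking for $Y$ the intersection of $V_{ij}$ with the other cones, and replace $g_i|_P$ by the result. The new $g_i$ is an embedding, since it embeds $P$ in $Q_j$ and is unchanged on $C_i\setminus P$, whose image misses $Q_j$. Conditions (i) and (ii) still hold. So does (iii), since the base stays in $Q_i$ during both homotopies. In addition, we now have
$$g_i(C_i)\cap Q_j\subset V_{ij}.\tag{2}$$

Carry out this step for every ordered pair $(i,j)$. A later step for $(i,l)$ preserves (2), because $V_{il}\cap Q_j\subset V_{ij}$. At the end, the cones $\Gamma_i=g_i(C_i)$ are disjoint and lie in the wall.

**The balls.** Apply Lemma 2.3(b) to obtain a filling $B_0,\dots,B_s$. By (ii), the intersection $\Gamma_i\cap Q_i$ is the base of the cone $\Gamma_i$. By (iii), its inclusion in $Q_i$ is a homotopy equivalence. Hence $Q_i\cup\Gamma_i$ is contractible, and so is $B_i$.

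Recall that if a polyhedron $X$ collapses to $X_0$, and $A\subset X$ is a subpolyhedron, then $X$ collapses to a polyhedron $X_0\cup T$ containing $A$, with $\dim T\le\dim A+1$ [Z, Chapter 7]. Take $X=Q_i$, $X_0=K_i$ and $A=\Gamma_i\cap Q_i$. We find that $Q_i\cup\Gamma_i$ collapses to $K_i\cup T\cup\Gamma_i$, which has dimension at most $d+1\le n-3$.

Thus $B_i$ is PL homeomorphic to a regular neighborhood of a polyhedron of codimension at least three. General position gives $\pi_1(\partial B_i)\cong\pi_1(B_i)=1$. By the PL $h$-cobordism theorem [RS, Chapter 6], a compact contractible PL manifold of dimension at least six with simply connected boundary is a ball. Theorem 2.4 completes the proof. ∎

**Corollary 4.2.** *If $n\ge6$ and $\operatorname{cat}M=k$, then*
$$\operatorname{Crit}M\le k+\left\lceil\frac{n-k+1}{\lfloor n/3\rfloor}\right\rceil.$$

*Proof.* Put $b=\lfloor n/3\rfloor\ge2$, and apply Properties 3.2 with $r=\lceil(n-k+1)/b\rceil$ intervals of at most $b$ elements each. A simplex of $K'$ is a chain of simplices of $K$. The members of a monochromatic chain have equal weights, and so have distinct defects lying in one interval. Hence such a chain has at most $b$ members, and a chain in two colors has at most $2b$. We may take $d=b-1$ and $e=2b-1$ in Theorem 4.1, since $3b-2\le n-2$ and $2b+2\le n$. ∎

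We can now answer Problem 2.2.

**Corollary 4.3.** *Let $M$ be a closed connected smooth manifold which is not an exotic $4$-sphere. Then*
$$\operatorname{cat}M+1\le\operatorname{Crit}M\le\operatorname{cat}M+3.$$

*Proof.* The first inequality is the theorem of [LS]. Put $k=\operatorname{cat}M$. If $n\le k+2$, the second follows from $\operatorname{Crit}M\le n+1$. If $k=1$, then $M$ is a homotopy sphere (see [DKR]), and $\operatorname{Crit}M=2$ for $S^4$ and for all homotopy spheres of dimension at least five ([Sm], [KM]). The remaining cases are $n\ge6$ with $k\ge2$, and $(n,k)=(5,2)$.

Let $n\ge6$ and $k\ge2$. Corollary 4.2 gives the result unless $k=2$ and $n=3b+2$ with $b\ge2$. In that case, apply Properties 3.2 with the intervals
$$\{0,\dots,b\},\qquad\{b+1,\dots,2b\},\qquad\{2b+1,\dots,3b\}.$$
There are at most five colors, and we may take $d=b$. If a chain in two colors had $2b+2$ members, all their defects would lie in the first interval. Their dimensions would then be at most $b+2$, which allows only $b+3<2b+2$ members. So we may take $e=2b$. Since $d+e=n-2$ and $2d+4\le n$, Theorem 4.1 gives $\operatorname{Crit}M\le5$.

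Finally, let $(n,k)=(5,2)$. A closed manifold of dimension at least three and category two has free fundamental group [DKR]. Let $U$ be a regular neighborhood of a wedge of circles representing a basis of $\pi_1(M)$, and put $W=\overline{M\setminus U}$. By general position, the inclusions induce isomorphisms
$$\pi_1(\partial U)\cong\pi_1(W)\cong\pi_1(M).$$
If an $n$-dimensional cobordism is $r$-connected relative to its incoming boundary and $r\le n-4$, it has a handle decomposition without handles of index at most $r$ [W]. Hence $M$ is built from $U$, which consists of a $0$-handle and $1$-handles, by adding handles of index at least two, in order of index.

The attaching circles of the $2$-handles are null-homotopic in the $4$-manifold $\partial U$, where homotopic links are isotopic. We may therefore move them off the $1$-handles. The handles with indices in $\{0\}$, $\{1,2\}$, $\{3\}$, $\{4\}$ and $\{5\}$ now form five pieces, each a disjoint union of balls, and Theorem 2.4 applies. ∎

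**Remark 4.4.** The constant $3$ cannot be replaced by $1$. There are closed manifolds $N$ with $\operatorname{cat}(N\setminus\{p\})=\operatorname{cat}N$ ([I1], [LSV]). A function on $N$ with finitely many critical points may be adjusted to have a unique absolute maximum $p$, and a sublevel set just below it is a deformation retract of $N\setminus\{p\}$. This set contains at least $\operatorname{cat}N+1$ critical points, so $\operatorname{Crit}N\ge\operatorname{cat}N+2$.

The best constant in Corollary 4.3 is therefore $2$ or $3$, and we do not decide which. For an exotic $4$-sphere, should one exist, we have only $\operatorname{Crit}M\le5=\operatorname{cat}M+4$.

## 5. Manifolds of Large Category

When $\operatorname{cat}M=n$, as for the manifolds of [RO], the Lusternik–Schnirelmann estimate is exact. Theorem 4.1 shows that about half as much category is enough. This gives a counterpart for critical points of Singhof's theorem on coverings by balls.

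**Theorem 5.1.** *If $\operatorname{cat}M\ge n/2+2$, then $\operatorname{Crit}M=\operatorname{cat}M+1$.*

*Proof.* Put $k=\operatorname{cat}M$. If $n\le5$, the hypothesis forces $k=n$, so assume $n\ge6$. Take $U_i$ and $w_0$ as in the proof of Property 3.2(1). Color $\sigma$ by $\dim\sigma$ if $\dim\sigma\le k$, and by $w_0(\sigma)$ otherwise.

In a chain of color $i$ with at least two members, the largest member has dimension greater than $k$, and hence lies in $U_i$. So every component of $K_i$ is a point or lies in $U_i$, and the coloring is categorical. A chain has at most $n-k$ members of dimension greater than $k$, and at most one further member of each color. Theorem 4.1 therefore applies with $d=n-k$ and $e=n-k+1$. ∎

**Corollary 5.2.** *Let $M$ be orientable, and let $u\in H^2(M;\mathbb R)$ vanish on $\pi_2(M)$. If $u^m\ne0$ for some $m$ with $4m\ge n+2$, then $\operatorname{Crit}M=\operatorname{cat}M+1$.*

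*Proof.* By [RO, Theorem 4.1], $u$ has category weight two. If $2m=n$, then $\operatorname{cat}M=n$ and we are done. Otherwise, Poincaré duality gives a class $v$ of positive degree with $u^mv\ne0$. Adding weights, we get $\operatorname{cat}M\ge2m+1\ge n/2+2$, and Theorem 5.1 applies. ∎

In particular, the estimate is exact for the product of a closed symplectically aspherical manifold with any closed connected symplectic manifold of smaller dimension.
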